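\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}

\title[Frobenius derivations]{Frobenius derivations, symplectic singularities and two-sided ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

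\begin{abstract}
We show that the finite dimensional representation theory of a quantisation of an arbitrary conical symplectic singularity depends only on the smallest rational affine subspace containing its parameter. The parameters admitting a module of given dimension form a finite union of rational affine subspaces, and those where the algebra is not simple form a countable one. The proof rests on a derivation of the universal quantisation in large positive characteristic, which lifts the Artin--Schreier vector field on the parameter space. As an application, we attach to every ideal of a symplectic reflection algebra $A_{1,\bc}$ a Poisson ideal of the Poisson order $A_{0,\operatorname{Im}\bc}$ with the same associated variety. This answers a question of Brown and Gordon, after a necessary change of parameter.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}\label{start}
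Few expectations in representation theory have proved as reliable as this one: in a natural family of algebras, interesting things happen along affine subspaces with rational equations. The integrality of highest weights is the first instance, and the singular parameters of Cherednik algebras are a more recent one. Such linearity has usually been read off from a classification of modules, and so has depended on a triangular decomposition, a Hecke algebra or a quiver.

In this paper we prove it for the quantisations of all conical symplectic singularities. These include the central reductions of semisimple enveloping algebras and of finite $W$-algebras, the quantisations of quiver varieties and of covers of nilpotent orbits, and all spherical symplectic reflection algebras. We need neither a symplectic resolution nor a Hamiltonian torus action.

\subsection{}\label{results}
Let $X$ be a conical symplectic singularity. Its filtered quantisations $\cA_\lambda$ are indexed by the points of a complex vector space $\h$, which has a natural rational structure. The details are recalled in Section \ref{qss}. The \textit{rational hull} $\langle\lambda\rangle$ of $\lambda\in\h$ is the smallest affine subspace of $\h$ which is defined over $\Q$ and contains $\lambda$. In Theorems \ref{main} and \ref{ideals} we prove the following.
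\begin{itemize}
\item \textit{If $\langle\lambda\rangle=\langle\mu\rangle$, there is a dimension-preserving equivalence between the categories of finite dimensional modules over $\cA_\lambda$ and over $\cA_\mu$.}
\item \textit{For each $N$, the set of $\lambda$ for which $\cA_\lambda$ has an $N$-dimensional module is a finite union of rational affine subspaces.}
\item \textit{The set of leaf closures in $X$ which are associated varieties of ideals of $\cA_\lambda$ depends only on $\langle\lambda\rangle$. The set of $\lambda$ for which $\cA_\lambda$ is not simple is a union of rational affine subspaces.}
\end{itemize}
Thus finite dimensional representations cannot distinguish $\sqrt2$ from $\pi$, and an isolated parameter at which a module of given dimension exists must be rational. The same statements hold for the full symplectic reflection algebras of Etingof and Ginzburg.

\subsection{}\label{history}
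Results of this kind were known for particular families: enveloping algebras \cite{So}, Kleinian singularities \cite{CBH}, torus invariant differential operators \cite{MV}, and certain quiver varieties \cite{BL}, among others. Linear families of modules for wreath products were constructed in \cite{EM}. In greater generality the available results are upper bounds. Etingof showed by reduction modulo $p$ that symplectic reflection algebras are generically simple, \cite[Theorem 4.2.1]{Lo1}. Losev showed that the supports in $\h$ of Harish-Chandra bimodules are closed and described their asymptotic cones, \cite[2.4]{Lo4}. For symplectic resolutions, a conjectural picture in terms of hyperplanes is set out in \cite{BL} and \cite{Lo6}. What we add is an existence statement: a module at an irrational parameter forces there to be one at every point of the rational hull.

\subsection{}\label{question}
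Linearity allows us to follow a representation to infinity along a line in $\h$, where the quantisation degenerates to a Poisson order. We show in Theorem \ref{blocks} that \textit{the category of finite dimensional $\cA_\lambda$-modules is a direct sum of subcategories indexed by the zero-dimensional symplectic leaves of the Poisson deformation of $X$ with parameter $\operatorname{Im}\lambda$}.

At the end of \cite{BG}, Brown and Gordon ask whether an ideal of a symplectic reflection algebra $A_{1,\bc}$ can be related to an ideal of $A_{0,\bc}$, rather than only to its associated graded ideal in $A_{0,\mathbf 0}$. If the associated variety is to be preserved, this fails already for the group of order two, (\ref{remarks}). It becomes true on replacing $\bc$ by its imaginary part: by Theorem \ref{sramain}, \textit{every primitive ideal of $A_{1,\bc}$ determines a symplectic leaf of the centre of $A_{0,\operatorname{Im}\bc}$ with the same associated variety}.

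\subsection{}\label{method}
The principle behind \cite[Theorem 4.2]{BG} is that a derivation of a family of finite dimensional algebras makes the fibres isomorphic along the induced flow. In characteristic zero the family $\cA_\lambda$ supplies no derivations which would serve our purpose. Our main construction, Theorem \ref{frob}, is that \textit{modulo every large prime $p$ it has a derivation lifting the vector field}
\[
\sum_i (x_i^p-x_i)\,\partial/\partial x_i
\]
\textit{on $\h$}. The model is the Weyl algebra, where $x\mapsto x^py^{p-1}$, $y\mapsto 0$ is a derivation sending $xy$ to $(xy)^p-xy$. As $p$ varies, the vectors $\lambda^p-\lambda$ account for all directions in $\langle\lambda\rangle$, and this brings us back to characteristic zero.

The appearance of the Artin--Schreier map in modular quantisation is due in this setting to Bezrukavnikov and Kaledin, \cite{BK2}, \cite{Ka2}, and the torus bundle we use comes from Kaledin's twistor deformations. Their work concerns the centre of the quantisation, about which we need no information. The deduction of rationality from congruences at almost all primes is in the spirit of Katz's proof of the monodromy theorem, \cite{Kat}.

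\subsection{}
Section \ref{qss} collects what we need about quantisations. The derivation is constructed in Section \ref{fd}, and Section \ref{zero} explains how to use it in characteristic zero. The results of (\ref{results}) are proved in Section \ref{reps}, and Section \ref{sra} treats the ideals of symplectic reflection algebras.

\subsection{}
Except in Sections \ref{fd} and \ref{zero} and in (\ref{modp}), the base field is $\C$. We should stress that we do not classify modules or ideals at rational parameters, where the hull is a single point. That problem remains.

\section{Quantised symplectic singularities}\label{qss}

\subsection{Definition and notation}\label{setup}
Let $X$ be a \textit{conical symplectic singularity}. That is, $X$ is an affine variety with symplectic singularities, and $\C[X]$ is a connected $\mathbb N$-graded algebra whose Poisson bracket has degree $-\ell<0$. By \cite[Theorem 2.3]{Ka1}, $X$ has finitely many symplectic leaves.

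The following facts are due largely to Namikawa; see \cite{Na1}, \cite[Section 2]{Lo5} and \cite[2.2]{Lo4}. There is a $\C^*$-equivariant $\Q$-factorial terminalisation $Y\to X$, and the first Chern class identifies $\operatorname{Pic}(Y)\otimes\C$ with
\[
\h:=H^2(Y^{\mathrm{reg}},\C).
\]
This defines the rational and real structures of $\h$. Put $P=\C[\h]$, with linear functions in degree $\ell$. There is a universal graded Poisson deformation $\cY\to\h$ of $Y$. It is Cohen--Macaulay, and projective over the deformation $\cX=\operatorname{Spec}\C[\cY]$ of $X$. The singular locus of $\cX$ has codimension at least $3$, \cite[3.2]{Lo4}. The locus $\cY^\circ$ where $\cY\to\h$ is smooth has symplectic fibres, and its complement has codimension at least $4$.

Choose ample line bundles $L_1,\ldots,L_r$ on $Y$ whose classes form a basis of $\h$, and let $x_1,\ldots,x_r\in P$ be the dual basis. The $L_i$ extend to equivariant ample line bundles on $\cY$. Write $L^m=\bigotimes_i L_i^{m_i}$ for $m\in\Z^r$. For $m\in\mathbb N^r$ the higher cohomology of $L^m$ on $\cY$ vanishes, by Kawamata--Viehweg vanishing on $Y$ and the graded Nakayama lemma. Hence, by depth,
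\begin{equation}\label{van}
H^0(\cY^\circ,L^m)=H^0(\cY,L^m),\qquad H^1(\cY^\circ,L^m)=H^2(\cY^\circ,L^m)=0\qquad (m\in\mathbb N^r).
\end{equation}

\subsection{Quantisation}\label{quant}
Let $\cD$ be the canonical graded quantisation of $\cY^\circ$ over $\h$, \cite{BK1}. It is a flat and complete sheaf of $P[[\hbar]]$-algebras, with $\hbar$ in degree $\ell$. Let $\cA_\hbar$ be the algebra of its $\C^*$-finite global sections, let $\cA=\cA_\hbar/(\hbar-1)$, and let $\cA_\lambda$ be the fibre of $\cA$ at $\lambda\in\h$. Then $\cA_\hbar/(\hbar)=\C[\cX]$, and the $\cA_\lambda$ are precisely the filtered quantisations of $\C[X]$, \cite{Lo5}. We use two further properties of $\cD$.
\begin{enumerate}
\item It is \textit{even}: it has a graded $P$-linear anti-involution $\tau$ which is the identity modulo $\hbar$ and sends $\hbar$ to $-\hbar$, \cite[2.3]{Lo2}.
\item Each $L^m$ has a quantisation to a graded $\cD$-bimodule $\cD_m$ on which
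\begin{equation}\label{shift}
[x_i,a]=\hbar\, m_i\,a ,
\end{equation}
and $\cD_m$ is unique up to a unique isomorphism lifting the identity of $L^m$; see \cite[5.1]{BPW} and \cite[3.2]{Lo4}.
\end{enumerate}
Let us recall the reason for the uniqueness in (2). By (\ref{van}) two such bimodules are isomorphic as left modules, so they differ by a graded $P[[\hbar]]$-linear automorphism of $\cD$ which is trivial modulo $\hbar$. If this were not the identity, its leading term in $\hbar$ and the $x_i$ would give a non-zero closed $1$-form of degree at most $0$ on $Y^{\mathrm{reg}}$. But $H^1(Y^{\mathrm{reg}},\C)=0$, by \cite{Na2}, and non-constant homogeneous functions have positive degree. The isomorphism is unique because $\hbar\cA_\hbar$ is zero in degree $0$.

\subsection{Symplectic reflection algebras}\label{sradefs}
Let $(V,\omega)$ be a symplectic vector space and $\Gamma$ a finite subgroup of $\operatorname{Sp}(V)$. Let $\mathfrak c$ be the space of class functions $\bc:s\mapsto c_s$ on the set of symplectic reflections of $\Gamma$. The algebra $A_{t,\bc}$ of \cite{EG} is the quotient of $T(V)\ast\Gamma$ by the relations
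\[
xy-yx=t\,\omega(x,y)+\sum_s c_s\,\omega_s(x,y)\,s\qquad(x,y\in V),
\]
where $\omega_s$ agrees with $\omega$ on $\operatorname{Im}(1-s)$ and has radical $\operatorname{Ker}(1-s)$. Write $Z_\bc$ for the centre of $A_{0,\bc}$. Let $\bH$ be the filtered $\C[\mathfrak c]$-algebra with fibres $A_{1,\bc}$, and let $e\in\C\Gamma$ be the averaging idempotent.

Take $X=V/\Gamma$. By \cite{Be} and \cite[3.7]{Lo5} there is an isomorphism of filtered algebras $e\bH e\cong\cA$, lying over an affine isomorphism $\mathfrak c\cong\h$. We use it to identify $\C[\mathfrak c]$ with $P$. The affine functions defined over $\Q$ are then spanned by $1$ and the functions $\bc\mapsto\sum_{1\neq s\in\Gamma'}c_s\chi(s)$. Here $\Gamma'$ is a point stabiliser whose fixed space has codimension $2$, and $\chi$ is a character of $\Gamma'$. In particular, restriction of parameters to a point stabiliser is defined over $\Q$, and
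\[
(\operatorname{Im}\bc)_s=\tfrac1{2i}\big(c_s-\overline{c_{s^{-1}}}\big).
\]

\subsection{Poisson orders}\label{orders}
From now on $\cH$ denotes either $\cA$, for arbitrary $X$, or $\bH$, for $X=V/\Gamma$. Its fibres are written $\cH_\lambda$. Let $\cH_u$ be the Rees algebra of $\cH$, with $u$ in degree $1$. Thus $\cA_u$ is obtained from $\cA_\hbar$ by adjoining a central element $u$ with $u^\ell=\hbar$.

In both cases $\gr\cH$ is a finite module over its centre $Z=\C[\cX]$; for $\bH$ see \cite[Theorem 3.1]{EG}. Every $z\in Z$ has a lift $\hat z\in\cH_u$ with $[\hat z,\cH_u]\subseteq u^\ell\cH_u$. The derivations $u^{-\ell}\ad\hat z$ make $\gr\cH$ a Poisson $Z$-order, as in \cite[2.2]{BG}. We write $\cH^0_\mu$ and $X_\mu$ for the fibres of $\gr\cH$ and $\cX$ at $\mu\in\h$. When $\cH=\bH$ these are $A_{0,\bc}$ and $\operatorname{Maxspec}Z_\bc$, where $\bc$ corresponds to $\mu$ under the linear part of $\mathfrak c\cong\h$.

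\subsection{The torus bundle}\label{torus}
The uniqueness in (\ref{quant})(2) provides associative isomorphisms $\cD_m\otimes_\cD\cD_{m'}\cong\cD_{m+m'}$. Interchanging the two sides of $\cD_m$ by means of $\tau$ preserves (\ref{shift}). So, again by uniqueness, $\tau$ extends to an anti-involution of $\bigoplus_m\cD_m$ which is trivial modulo $\hbar$. Define
\[
\cC=\bigoplus_{m\in\mathbb N^r}\Gamma(\cY^\circ,\cD_m)^{\mathrm{fin}} .
\]
We call $m$ the \textit{weight}, and keep the word \textit{degree} for the $\C^*$-grading. The weight zero part of $\cC$ is $\cA_\hbar$. By (\ref{van}), $\cC/(\hbar)=\bigoplus_{m\in\mathbb N^r}H^0(\cY,L^m)$, a finitely generated commutative algebra. After twisting the equivariant structures of the $L_i$ we may assume that degree is a connected $\mathbb N$-grading of $\cC$.

Let $U=\operatorname{Spec}_{\cY^\circ}\bigoplus_{m\in\Z^r}L^m$, a torus bundle over $\cY^\circ$. Choose finitely many homogeneous elements $s_j$ of $\cC/(\hbar)$, whose weights have all entries positive, and whose non-vanishing loci form an affine open cover of $\cY^\circ$. Then $U$ is covered by the affine open sets $U_j=\operatorname{Spec}\,(\cC/(\hbar))[s_j^{-1}]$, and so inherits a Poisson bracket from $\cC$.

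\begin{lem}
The Poisson variety $U$ is symplectic.
\end{lem}
\begin{proof}
By (\ref{shift}), $\xi_i:=\{x_i,-\}$ acts by $m_i$ in weight $m$. So the $\xi_i$ form a basis of the vertical tangent space of $U\to\cY^\circ$ at each point. A covector in the kernel of the Poisson bivector kills the $\xi_i$, so it comes from a covector in the corresponding kernel on $\cY^\circ$. It therefore has the form $\sum a_i\,dx_i$. Then $\sum a_i\xi_i=0$, and all the $a_i$ vanish.
\end{proof}

\subsection{Reduction modulo $p$}\label{modp}
Choose homogeneous generators of $\cC/(\hbar)$ and a Gr\"obner basis of their relations. The ordered standard monomials in lifts of the generators form a $\C[\hbar]$-basis of $\cC$, and $\cC$ is presented by finitely many straightening relations. If a finitely generated subring $S$ of $\C$ contains their coefficients, the $S[\hbar]$-span of this basis is a finitely presented $S$-form of $\cC$. Its weight zero part is a finitely presented form of $\cA_\hbar$. Enlarging $S$, we may assume that all the objects introduced above are defined and flat over $S$.

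By a \textit{residue field} we mean a field $k=S/\mathfrak s$ with $\mathfrak s$ maximal. It is finite, and we write $p$ for its characteristic. A subscript $k$ denotes base change. We shall freely enlarge $S$, and can thereby exclude finitely many $p$.

By generic flatness we may assume that for every residue field $U_k$ is smooth and symplectic, $\cY_k$ is Cohen--Macaulay, the codimension bounds of (\ref{setup}) hold, and $H^*(\cY_k,\cO)$ is $\cA_{\hbar,k}/(\hbar)$, in cohomological degree zero. Therefore
\begin{equation}\label{vanp}
H^0(\cY^\circ_k,\cO)=\cA_{\hbar,k}/(\hbar),\qquad H^1(\cY_k^\circ,\cO)=H^2(\cY_k^\circ,\cO)=0 .
\end{equation}

\section{The Frobenius derivation}\label{fd}

\subsection{}\label{frob}
This section is devoted to the following result.

\begin{thm}
For $S$ large enough and every residue field $k$, there is a $k$-linear derivation $D$ of $\cH_k$ such that
\[
D(x_i)=x_i^p-x_i\qquad(1\le i\le r).
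\]
\end{thm}

We treat $\cA$ in (\ref{lead})--(\ref{param}) and $\bH$ in (\ref{lifth}). Fix $k$, with $p$ prime to $2\ell$, and drop it from the notation for the rest of the section.

We identify vector fields on $U$ with $1$-forms, so that $\{f,-\}$ corresponds to $df$. This raises degrees by $\ell$, and identifies Poisson vector fields with closed forms. If $v$ corresponds to $\alpha$ then
\begin{equation}\label{pair}
v(x_i)=-\alpha(\xi_i).
\end{equation}
Let $E$ be the Euler vector field of the grading by degree. For a form $\alpha$ of degree $w$, Cartan's formula reads
\begin{equation}\label{cartan}
d\iota_E\alpha+\iota_Ed\alpha=w\alpha .
\end{equation}

\subsection{The leading term}\label{lead}

\begin{lem}
There is a Poisson vector field $D_1$ on $U$, of weight $0$ and degree $\ell(p-1)$, such that $D_1(x_i)=x_i^p$ for all $i$.
\end{lem}
\begin{proof}
Let $\eta$ be the $1$-form corresponding to $\ell^{-1}E$. It has weight $0$ and degree $\ell$, and $\eta(\xi_i)=-x_i$ by (\ref{pair}). On $U_j$ write $\eta=\sum f\,dg$, where $f$ and $g$ are homogeneous for both gradings and each term has weight $0$ and degree $\ell$. Put
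\[
\theta_j=\sum f^pg^{p-1}dg .
\]
This form is closed, of weight $0$ and degree $p\ell$. Since $\xi_i(g)$ is an integer multiple of $g$,
\[
\theta_j(\xi_i)=\eta(\xi_i)^p=-x_i^p .
\]

Modulo exact forms, $\theta_j$ is the image of $\eta$ under the inverse Cartier operator, \cite[Theorem 7.2]{Kat}, so it does not depend on the chosen expression for $\eta$. Hence $\theta_j-\theta_{j'}=dh_{jj'}$ on $U_j\cap U_{j'}$. We can take $h_{jj'}$ of weight $0$ and degree $p\ell$, so that $h$ is a \v Cech cochain of $\cO_{\cY^\circ}$. Its coboundary is killed by $d$, and is therefore the $p$th power of a $2$-cocycle. By (\ref{vanp}) that cocycle is the coboundary of a homogeneous $1$-cochain $g$. Replacing $h$ by $h-g^p$ makes $h$ a cocycle without changing $dh$. By (\ref{vanp}) again, $h_{jj'}=h_j-h_{j'}$ for homogeneous functions $h_j$ of weight $0$.

The forms $\theta_j-dh_j$ now glue to a closed form $\theta$ on $U$, and still $\theta(\xi_i)=-x_i^p$. Take $D_1$ to be the corresponding vector field.
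\end{proof}

\subsection{Lifting the derivation}\label{lift}
Modulo $\hbar^n$, a lift of $s_j$ is ad-nilpotent and generates an Ore set. Localising, we obtain algebras $\cC_n(U_j)$, free over $k[\hbar]/(\hbar^n)$ and deforming $\cO(U_j)$, and likewise for intersections of the $U_j$. They carry both gradings and the anti-involution $\tau$. They also carry the bracket $\{a,b\}=\hbar^{-1}[a,b]$, computed using lifts to $\cC_{n+1}$. This bracket is preserved by $\tau$.

An \textit{admissible derivation of level $n$} is a family of $k[\hbar]$-linear endomorphisms of the $\cC_n(U_j)$ which
\begin{enumerate}
\item are derivations of both the product and the bracket;
\item have weight $0$ and degree $\ell(p-1)$, and commute with $\tau$;
\item agree on intersections.
\end{enumerate}
Thus $D_1$ is admissible of level $1$.

\begin{prop}
The derivation $D_1$ lifts to an admissible derivation of level $2p$.
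\end{prop}
\begin{proof}
Suppose given an admissible derivation of level $n$, with $1\le n<2p$. Lift it to a homogeneous $k[\hbar]$-linear endomorphism $\delta_j$ of $\cC_{n+1}(U_j)$. Then
\[
\delta_j(ab)-\delta_j(a)b-a\delta_j(b)=\hbar^n\phi(a,b),
\]
where $\phi$ is a Hochschild $2$-cocycle of $\cO(U_j)$. It is symmetric, because $[a,b]=\hbar\{a,b\}$ and $\delta_j$ is a derivation of the bracket modulo $\hbar^n$. So $\phi$ defines a commutative square zero extension of $\cO(U_j)$, which splits since $U_j$ is smooth. Thus $\phi$ is a coboundary, and we may take $\delta_j$ to be a homogeneous derivation of the product. Replacing it by $\frac12(\delta_j+\tau\delta_j\tau)$, we may also assume that it commutes with $\tau$.

Now write
\[
\delta_j\{a,b\}-\{\delta_ja,b\}-\{a,\delta_jb\}=\hbar^n\psi_j(a,b),\qquad \delta_j-\delta_{j'}=\hbar^nv_{jj'} .
\]
The $v_{jj'}$ are vector fields. By the Leibniz rule $\psi_j$ is a bivector field, and by the Jacobi identity it is a Poisson cocycle. Regard $v_{jj'}$ as a $1$-form and $\psi_j$ as a closed $2$-form. We choose the sign of the latter identification so that adding $\hbar^nv$ to $\delta_j$ adds $dv$ to $\psi_j$. In particular $\psi_j-\psi_{j'}=dv_{jj'}$. All these forms have weight $0$ and degree
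\[
w=\ell(p-n).
\]

Suppose that $n$ is odd. Then $\tau$ acts by $-1$ on $\hbar^n\cC_{n+1}(U_j)$, and trivially modulo $\hbar$. Since the $\delta_j$ commute with $\tau$, this forces $\psi_j=0$ and $v_{jj'}=0$. So the $\delta_j$ are already admissible.

Suppose that $n$ is even. Then $n\ne p$, so $w$ is non-zero in $k$. Moreover, adding $\hbar^nv$ to $\delta_j$ does not disturb its commutation with $\tau$. By (\ref{cartan}), subtracting $\hbar^nw^{-1}\iota_E\psi_j$ from $\delta_j$ makes $\psi_j=0$. The new $v_{jj'}$ are closed, so $v_{jj'}=dh_{jj'}$ with $h_{jj'}=w^{-1}\iota_Ev_{jj'}$. This is a $1$-cocycle of $\cO_{\cY^\circ}$, so by (\ref{vanp}) we have $h_{jj'}=h_j-h_{j'}$ with $h_j$ homogeneous. The derivations $\delta_j-\hbar^n\,dh_j$ are admissible of level $n+1$.
\end{proof}

\subsection{The action on the parameters}\label{param}
By (\ref{vanp}) and induction on $n$, the compatible families of weight $0$ elements of the $\cC_n(U_j)$ are exactly the elements of $\cA_\hbar/(\hbar^n)$. So Proposition \ref{lift} gives a derivation $D$ of $\cA_\hbar/(\hbar^{2p})$, of degree $\ell(p-1)$.

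By (\ref{modp}), $\cA_\hbar$ has a homogeneous presentation over $k[\hbar]$ in degrees bounded independently of $k$. We may assume that the bound is at most $p\ell$. Lift the values of $D$ on the generators homogeneously to $\cA_\hbar$. The derivative of a relation then has degree less than $2p\ell$ and lies in $\hbar^{2p}\cA_\hbar$, so it is zero. Hence $D$ lifts to a $k[\hbar]$-linear derivation of $\cA_\hbar$. We claim that
\begin{equation}\label{AS}
D(x_i)=x_i^p-\hbar^{p-1}x_i .
\end{equation}

Let $a\in\cC_{2p}(U_j)$ have weight $m$. Applying $D$ to $\{x_i,a\}=m_ia$, and noting that $D(a)$ also has weight $m$, we find that $\{D(x_i),a\}=0$. The right side of (\ref{AS}) is central in $\cC$, since $x_ia=a(x_i+\hbar m_i)$. So the difference $q$ of the two sides of (\ref{AS}) has zero bracket with all of $\cC_{2p}(U_j)$. It has degree $p\ell$, is fixed by $\tau$, and is divisible by $\hbar$ thanks to Lemma \ref{lead}.

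Suppose that $q\neq0$, and let $\hbar^ng$ be its leading term, with $1\le n\le p$. Then $g$ is a non-zero Casimir on the symplectic variety $U$, so $dg=0$ and $\ell(p-n)g=E(g)=0$. Hence $n=p$, and $q$ is a scalar multiple of $\hbar^p$. But $\tau(\hbar^p)=-\hbar^p$, a contradiction. This proves (\ref{AS}). Setting $\hbar=1$ proves Theorem \ref{frob} for $\cA$.

\subsection{Symplectic reflection algebras}\label{lifth}
Now let $X=V/\Gamma$. Extend $D$ $u$-linearly to $\cA_u=e\bH_ue$, and consider the right $\cA_u$-module $M=\bH_ue$. Put $M_0=M/uM$. In characteristic zero, $M_0$ and $\gr\bH$ are maximal Cohen--Macaulay $Z$-modules and $\gr\bH=\End_Z(M_0)$. Indeed this is standard at $\bc=\mathbf0$, \cite[Theorem 1.5]{EG}, and it passes to the flat graded family by Nakayama's lemma. Enlarging $S$, we may assume the same over $k$. So $M_0$ is locally free on $\cX^{\mathrm{reg}}$. As the complement of $\cX^{\mathrm{reg}}$ has codimension at least $3$,
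\begin{equation}\label{vanend}
H^0(\cX^{\mathrm{reg}},\mathcal End\,M_0)=\gr\bH,\qquad H^1(\cX^{\mathrm{reg}},\mathcal End\,M_0)=0 .
\end{equation}

Fix $n$. Cover $\cX^{\mathrm{reg}}$ by principal open sets defined by homogeneous functions, and localise $\cA_u/(u^n)$ and $M/u^nM$ as in (\ref{lift}). The localised modules are projective, so each admits a homogeneous $k[u]$-linear endomorphism $\nabla$ with
\[
\nabla(ma)=\nabla(m)a+mD(a).
\]
The differences of these operators form a $1$-cocycle of $\mathcal End(M/u^nM)$, which is an iterated extension of copies of $\mathcal End\,M_0$. By (\ref{vanend}) we can therefore choose the operators to agree on intersections. By (\ref{vanend}) and induction on $n$, the algebra of global sections of $\mathcal End(M/u^nM)$ is $\bH_u/(u^n)$.

Thus $[\nabla,-]$ is a homogeneous derivation of $\bH_u/(u^n)$ sending $x_i$ to $D(x_i)$. For $n$ large it lifts to $\bH_u$, by the degree argument of (\ref{param}). Setting $u=1$ completes the proof of Theorem \ref{frob}. \qed

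\section{Return to characteristic zero}\label{zero}

\subsection{}\label{dense}
The next lemma says that, as $p$ varies, $p$th powers satisfy no linear relations beyond the rational ones. It is a version of a classical argument of Kronecker.

\begin{lem}
Let $S$ be a finitely generated subring of $\C$. Let $a_1,\ldots,a_n\in S$ be linearly independent over $\Q$, and let $b_1,\ldots,b_n\in S$. If $\sum_ja_j^pb_j=0$ in every residue field of $S$, then all the $b_j$ are zero.
\end{lem}
\begin{proof}
The hypothesis survives enlargement of $S$. So we may assume that $S$ is smooth over $\Z$, and that the algebraic closure $K_0$ of $\Q$ in $K=\operatorname{Fract}(S)$ is Galois over $\Q$. Each $S/pS$ is a reduced Jacobson ring, so $\sum a_j^pb_j\in pS$ for every prime $p$.

Let $W$ be the set of $b\in K^n$ for which there is a ring $S'=S[f^{-1}]$, containing the entries of $b$, with $\sum a_j^pb_j\in pS'$ for all $p$. We must show that $W=0$. It is a $K$-subspace. It is stable under every derivation of $K$, since such a derivation preserves a localisation of $S'$ and kills $a_j^p$ modulo $p$. So the reduced echelon basis of $W$ is killed by all derivations, and lies in $K_0^n$.

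Let $b\in W\cap K_0^n$ and $\sigma\in\operatorname{Gal}(K_0/\Q)$, and put $y=\sum a_j\sigma(b_j)$. By Chebotarev's theorem there are infinitely many primes $\mathfrak p$ of $K_0$ modulo which $b_j\equiv\sigma(b_j)^p$ for all $j$. For suitable $S'$ we thus have $y^p\in\mathfrak pS'$ for infinitely many $\mathfrak p$. If $y$ were non-zero, all these primes would generate the unit ideal of the finitely generated domain $S'[y^{-1}]$, which is impossible. So $y=0$.

Apply this to $\gamma b$, for $\gamma\in K_0$, and sum over $\sigma$. We get $\sum a_j\operatorname{Tr}(\gamma b_j)=0$. Hence $\operatorname{Tr}(\gamma b_j)=0$ for all $\gamma$ and $j$, and $b=0$.
\end{proof}

\subsection{Frobenius stable algebras}\label{transfer}
Let $B$ be a $P$-algebra which is a finite $P$-module, and write $\partial_i=\partial/\partial x_i$. We call $B$ \textit{Frobenius stable} if it has a form $B_S$, finite over $P_S=S[x_1,\ldots,x_r]$, such that $\sum_i(x_i^p-x_i)\partial_i$ lifts to a $k$-linear derivation of $B_k$ for every residue field $k$.

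\begin{prop}
Let $B$ be Frobenius stable and let $\lambda\in\h$. Over some Zariski neighbourhood of $\lambda$, the vector fields $\sum_i(x_i-\mu_i)\partial_i$, for $\mu\in\langle\lambda\rangle$, lift to derivations of $B$. In particular, so do the constant vector fields parallel to $\langle\lambda\rangle$.
\end{prop}
\begin{proof}
Choose a finite presentation $B_S=P_S\langle y_1,\ldots,y_n\rangle/(f_1,\ldots,f_m)$. Assigning values to the $y_j$ and differentiating the relations $P_S$-linearly gives a $P_S$-linear map $B_S^n\to B_S^m$. Let $Q_S$ be its cokernel, a finite $P_S$-module. Applying a vector field $v$ to the coefficients of the relations gives an element $\kappa(v)\in Q_S$, depending $P_S$-linearly on $v$. Then $v$ lifts to a derivation if and only if $\kappa(v)=0$. This criterion is compatible with base change in $S$ and with localisation on $\h$.

Write $\lambda=\nu_0+\sum_{j\ge1}a_j\nu_j$, where the $\nu_j$ are rational vectors and $1,a_1,a_2,\ldots$ are linearly independent over $\Q$. Then
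\[
\langle\lambda\rangle=\nu_0+\sum_{j\ge1}\C\nu_j .
\]
Write $\partial_\nu=\sum_i\nu_i\partial_i$ for the constant vector field with value $\nu$. Enlarge $S$ to contain the $a_j$ and the coordinates of the $\nu_j$, and let $\mathfrak m$ be the ideal of $P_S$ generated by the $x_i-\lambda_i$.

Fix $N$. Enlarge $S$ again, so that $Q_S/\mathfrak m^NQ_S$ is a free $S$-module and all residue characteristics exceed $N$. Over any residue field $x_i^p\equiv\lambda_i^p$ modulo $\mathfrak m^N$. So the hypothesis gives
\[
\kappa\Big(\partial_{\nu_0}-\sum_ix_i\partial_i\Big)+\sum_{j\ge1}a_j^p\,\kappa(\partial_{\nu_j})=0\qquad\text{in } Q_k/\mathfrak m^NQ_k .
\]
Apply Lemma \ref{dense} to each coordinate. It shows that $\kappa(\partial_{\nu_0}-\sum x_i\partial_i)$ and the $\kappa(\partial_{\nu_j})$, $j\geq 1$, lie in $\mathfrak m^NQ_\C$. As $N$ was arbitrary, Krull's intersection theorem shows that they vanish near $\lambda$. The vector fields in the statement are linear combinations of these.
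\end{proof}

\subsection{}\label{trivial}
We can now argue as in \cite[4.2]{BG}.

\begin{cor}
Let $B$ be Frobenius stable, let $\lambda\in\h$, and let $l$ be a line in $\langle\lambda\rangle$ through $\lambda$. Then $B|_l$ is isomorphic to a constant family of algebras over an analytic neighbourhood of each point of $l$ outside a finite set. This finite set contains no point whose rational hull is $\langle\lambda\rangle$. In particular, $B_\lambda\cong B_\mu$ whenever $\langle\lambda\rangle=\langle\mu\rangle$.
\end{cor}
\begin{proof}
Consider the Zariski open subset of $l$ near whose points the constant vector field along $l$ lifts to $B$. By the proposition it contains every point with hull $\langle\lambda\rangle$. A lift preserves the ideal generated by the equations of $l$, so it induces a connection on the coherent sheaf $B|_l$. Thus $B|_l$ is locally free there, and is analytically trivialised by its flat sections. These are closed under multiplication because the connection is a derivation. For the last claim take $l$ to be the line through $\lambda$ and $\mu$, and note that the complement of a finite set in $l$ is connected.
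\end{proof}

\section{Representations and ideals}\label{reps}

\subsection{The finite quotients}\label{finite}
For an algebra $R$, let $I_N(R)$ be the ideal generated by the values of the standard polynomial of degree $2N$. Put
\[
B_N=\cH/I_N(\cH).
\]
The standard polynomial is multilinear, so formation of $R/I_N(R)$ commutes with base change, and $I_N(R)$ is stable under all derivations. By the Amitsur--Levitzki theorem, every $\cH_\lambda$-module of dimension at most $N$ is a module over the fibre $B_{N,\lambda}$.

\begin{prop}
The algebra $B_N$ is a finite $P$-module, and is Frobenius stable.
\end{prop}
\begin{proof}
Give $B=B_N$ the quotient filtration, and let $B_u$ be its Rees algebra. For finiteness it is enough, by the graded Nakayama lemma, to show that the support of the $Z$-module $\gr B$ meets $X\subseteq\cX$ at most in the vertex.

Let $y$ be any other point of $X$. There are finitely many zero-dimensional leaves, so they are fixed by $\C^*$, and $y$ is not one of them. Hence there are $a,b\in Z$ vanishing at $y$ with $\{a,b\}(y)=1$. Lift them as in (\ref{orders}), and keep the same names for their images in $B_u$. As $B_u$ has no $u$-torsion, $\partial=u^{-\ell}\ad a$ is a derivation of $B_u$. Let $\mathfrak n$ be the preimage in $B_u$ of $\mathfrak m_y\gr B$. Then $\partial(\mathfrak n^j)\subseteq\mathfrak n^{j-1}$ and $\partial b\equiv1$ modulo $\mathfrak n$. For $f\in\mathfrak n^j$, the element
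\[
g=\sum_{i=0}^j\frac{(-1)^i}{(i+1)!}\,b^{i+1}\partial^i(f)
\]
lies in $\mathfrak n^{j+1}$ and satisfies $\partial g\equiv f$ modulo $\mathfrak n^{j+1}$. By successive approximation we find $b'$ in the $\mathfrak n$-adic completion $\hat B_u$ with $\partial b'=1$. Thus $[a,b']=u^\ell$.

Let $W$ be the graded $\C[u]$-algebra with two generators subject to this one relation. The Weyl algebra $W\otimes_{\C[u]}\C(u)$ is simple and satisfies no polynomial identity, so the homogeneous ideal $I_N(W)$ contains some power $u^n$. Since $\hat B_u$ satisfies the standard identity, $u^n\in\bigcap_j\mathfrak n^j$. Now $\mathfrak n$ is a polycentral ideal of a noetherian ring, so it has the Artin--Rees property, \cite[4.2.7]{MR}. Therefore $u^n\in u^n\mathfrak n$, and so $\mathfrak n=B_u$. That is, $y$ is not in the support of $\gr B$, as required.

Finally, put $B_S=\cH_S/I_N(\cH_S)$. Finiteness over $P$ is witnessed by finitely many relations, so $B_S$ is finite over $P_S$ for $S$ large. The derivation of Theorem \ref{frob} descends to $B_k=\cH_k/I_N(\cH_k)$.
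\end{proof}

\subsection{Linearity}\label{main}
We come to the first two results of (\ref{results}).

\begin{thm}
Let $\cH$ be the universal quantisation of a conical symplectic singularity, or the universal symplectic reflection algebra at $t=1$.
\begin{enumerate}
\item If $\langle\lambda\rangle=\langle\mu\rangle$, then the completions of $\cH_\lambda$ and $\cH_\mu$ with respect to their ideals of finite codimension are isomorphic topological algebras. In particular there is a dimension-preserving equivalence between their categories of finite dimensional modules.
\item For each $N\geq1$, the set $\Sigma_N$ of $\lambda\in\h$ for which $\cH_\lambda$ has an $N$-dimensional module is a finite union of rational affine subspaces.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By (\ref{finite}), the completion of $\cH_\lambda$ is $\varprojlim B_{N,\lambda}$. By Proposition \ref{finite} and Corollary \ref{trivial}, the set $T_N$ of isomorphisms $B_{N,\lambda}\to B_{N,\mu}$ is non-empty. It is a torsor under the algebraic group $\operatorname{Aut}(B_{N,\lambda})$. For $M\ge N$ we have $B_{N,\lambda}=B_{M,\lambda}/I_N(B_{M,\lambda})$, so there are compatible maps $T_M\to T_N$. Their images are orbits of a decreasing sequence of closed subgroups, so they stabilise. Hence $\varprojlim T_N$ is non-empty.

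(2) The set $\Sigma_N$ is the image in $\h$ of the scheme of $N$-dimensional representations of $B_N$ on which $P$ acts by scalars, so it is constructible. It is stable under specialisation: given a map from $P$ to a discrete valuation ring, any finite dimensional $B_N$-module over the field of fractions contains a stable lattice, because $B_N$ is finite over $P$. So $\Sigma_N$ is closed.

Let $\lambda\in\Sigma_N$. The points with hull $\langle\lambda\rangle$ form the complement in $\langle\lambda\rangle$ of countably many proper subspaces, so they are Zariski dense. They lie in $\Sigma_N$ by (1), and hence $\langle\lambda\rangle\subseteq\Sigma_N$. Thus $\Sigma_N$ is a union of countably many rational affine subspaces. As $\C$ is uncountable, each irreducible component of $\Sigma_N$ is one of them.
\end{proof}

\subsection{Two-sided ideals}\label{ideals}
The \textit{associated variety} of an ideal $I$ of $\cH_\lambda$ is the support of $\gr(\cH_\lambda/I)$ in $X$. When $I$ is primitive it is the closure of a leaf, \cite{Gi}.

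Let $\cL$ be a leaf of $X$. The formal slice to $\cL$ is the formal neighbourhood of the vertex in a conical symplectic singularity $\underline X$. This is Kaledin's conjecture, proved in many cases in \cite{NO} and in general in \cite[Section 6]{XZ}. Underline the objects attached to $\underline X$. Restriction of cohomology classes gives a linear map $\rho:\h\to\underline\h$, defined over $\Q$. We use the following consequence of Losev's restriction functors and their adjoints, \cite[3.3]{Lo3}, \cite[2.4]{Lo4}:
\begin{equation}\label{slice}
\begin{gathered}
\overline\cL\textit{ is the associated variety of an ideal of }\cA_\lambda\textit{ if and only if}\\
\underline\cA_{\rho(\lambda)}\textit{ has a non-zero finite dimensional module.}
\end{gathered}
\end{equation}
These results are used only in this paragraph.

\begin{thm}
Let $X$ be a conical symplectic singularity and $\cL$ a leaf of $X$. Whether $\overline\cL$ is the associated variety of an ideal of $\cA_\lambda$ depends only on $\langle\lambda\rangle$, and the set of $\lambda$ for which this holds is a union of rational affine subspaces. The same two statements apply to the property that $\cA_\lambda$ is not simple.
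\end{thm}
\begin{proof}
By (\ref{slice}) the set in question is $\bigcup_N\rho^{-1}(\underline\Sigma_N)$. Since $\rho$ is defined over $\Q$ we have $\langle\rho(\lambda)\rangle=\rho\langle\lambda\rangle$. So the first two claims follow from Theorem \ref{main} for $\underline X$. As $\gr\cA_\lambda$ is a domain, $\cA_\lambda$ fails to be simple exactly when it has a primitive ideal whose associated variety is the closure of a non-open leaf. This gives the last claim.
\end{proof}

\subsection{Blocks and symplectic leaves}\label{blocks}
Write $\lambda=\lambda'+i\lambda''$, with $\lambda'$ and $\lambda''$ real.

\begin{thm}
There is a canonical direct sum decomposition of the category of finite dimensional $\cH_\lambda$-modules, with summands (possibly zero) indexed by the zero-dimensional symplectic leaves of $X_{\lambda''}$. In particular, each finite dimensional simple $\cH_\lambda$-module determines such a leaf.
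\end{thm}
\begin{proof}
Put $\lambda(z)=\lambda'+z\lambda''$. A rational affine subspace is stable under complex conjugation. So if it contains $\lambda(z)$ for one non-real $z$, it contains $\lambda(z)$ for all $z$. Hence $\langle\lambda(z)\rangle=\langle\lambda\rangle$ for all non-real $z$. Fix $N$ and put $B=B_N$. By Corollary \ref{trivial} the algebras $B_{\lambda(z)}$ form a locally trivial family over the upper half plane. Their central idempotents form a finite covering of the half plane, which is trivial. So the central idempotents of all these algebras are canonically identified.

Next specialise the Rees algebra $\cH_u$ by $x_j\mapsto\lambda''_j+u^\ell\lambda'_j$. The result is a $\C[u]$-algebra whose fibre at $u\neq0$ is $\cH_{\lambda(u^{-\ell})}$, and whose fibre at $0$ is the Poisson order $\cH^0_{\lambda''}$. Specialise $B_u$ in the same way and factor out the $u$-torsion, obtaining an algebra $B'$. The proof of Proposition \ref{finite} shows that $B'$ is finite over $\C[u]$. Its fibre at $u\ne0$ is $B_{\lambda(u^{-\ell})}$.

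The derivations $u^{-\ell}\ad\hat z$ of (\ref{orders}) act on $B'$. So the kernel of $\C[X_{\lambda''}]\to B'/uB'$ is a Poisson ideal of finite codimension. The maximal ideals containing it are minimal over it, hence Poisson, \cite[2.4]{BG}, and so are zero-dimensional leaves $y$ of $X_{\lambda''}$. They give a decomposition $1=\sum_y\epsilon_y$ into orthogonal central idempotents of $B'/uB'$.

The ring $\C\{u\}$ of convergent power series is henselian, so this decomposition lifts to $B''=B'\otimes_{\C[u]}\C\{u\}$. By Nakayama's lemma $\epsilon_yB''\epsilon_{y'}=0$ for $y\ne y'$. So the lifts are central, and therefore unique. Evaluate them at a small $u$ with argument $-\pi/2\ell$, and transport the result from $z=u^{-\ell}$ to $z=i$. We obtain orthogonal central idempotents of $B_{N,\lambda}$, with sum $1$, indexed by the leaves $y$. By uniqueness they are compatible as $N$ varies, and so they decompose the category.
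\end{proof}

\section{Symplectic reflection algebras}\label{sra}

\subsection{Parabolic subgroups}\label{parab}
Retain the notation of (\ref{sradefs}). By \cite[7.4]{BG}, a leaf $\cL$ of $V/\Gamma$ corresponds to the conjugacy class of a point stabiliser $\underline\Gamma$. Let $\underline A_{t,\bc}$ be the symplectic reflection algebra of $\underline\Gamma$, acting on the orthogonal complement of its fixed space, with parameter the restriction of $\bc$. Let $\underline Z_\bc$ be the centre of $\underline A_{0,\bc}$. The normaliser $\Xi=N_\Gamma(\underline\Gamma)$ acts on these algebras. Losev constructs canonical bijections as follows, \cite[Theorems 1.3.1 and 1.3.2]{Lo1}.
\begin{enumerate}
\item The primitive ideals of $A_{1,\bc}$ with associated variety $\overline\cL$ correspond to the $\Xi$-orbits of finite dimensional simple $\underline A_{1,\bc}$-modules.
\item The prime Poisson ideals of $Z_\bc$ with associated variety $\overline\cL$ correspond to the $\Xi$-orbits of zero-dimensional leaves of $\operatorname{Maxspec}\underline Z_\bc$.
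\end{enumerate}
Recall also that $A_{1,\bc}$ has finitely many primitive ideals, \cite{Gi}, and that the prime Poisson ideals of $Z_\bc$ are the ideals of the closures of its finitely many leaves, \cite[3.7 and 7.8]{BG}.

\subsection{}\label{sramain}
We can now deal with the question recalled in (\ref{question}).

\begin{thm}
Let $\Gamma$ be any finite subgroup of $\operatorname{Sp}(V)$, and let $\bc\in\mathfrak c$.
\begin{enumerate}
\item If $\langle\bc\rangle=\langle\mathbf d\rangle$, there is a bijection between the primitive ideals of $A_{1,\bc}$ and those of $A_{1,\mathbf d}$ which preserves associated varieties. The set of $\bc$ for which $A_{1,\bc}$ is not simple is a union of rational affine subspaces.
\item There is a canonical map $Q\mapsto\mathfrak p_Q$ from the primitive ideals of $A_{1,\bc}$ to the prime Poisson ideals of $Z_{\operatorname{Im}\bc}$, preserving associated varieties. In particular, the leaf defined by $\mathfrak p_Q$ has dimension $\operatorname{GKdim}(A_{1,\bc}/Q)$.
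\item The assignment
\[
I\longmapsto\Big(\bigcap_{Q\supseteq I}\mathfrak p_Q\Big)A_{0,\operatorname{Im}\bc}
\]
is an order-preserving map from the ideals of $A_{1,\bc}$ to the Poisson ideals of $A_{0,\operatorname{Im}\bc}$, preserving associated varieties.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Fix a leaf $\cL$. The restrictions of $\bc$ and $\mathbf d$ to $\underline\Gamma$ have the same rational hull, by (\ref{sradefs}). Choose $N$ larger than the dimension of every finite dimensional simple module over $\underline A_{1,\bc}$ or $\underline A_{1,\mathbf d}$. By Corollary \ref{trivial}, the two restrictions are joined by a path, in the complex line through them, along which $\underline B_N$ is locally trivial. Continuation along this path gives a bijection of simple modules. The group $\Xi$ acts on the family and fixes the line pointwise, so the bijection is $\Xi$-equivariant. Now apply (\ref{parab})(1). The second claim follows from (\ref{parab})(1) and Theorem \ref{main}(2), as in (\ref{ideals}).

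(2) Restriction to $\underline\Gamma$ commutes with taking imaginary parts. So Theorem \ref{blocks} gives a map from the finite dimensional simple $\underline A_{1,\bc}$-modules to the zero-dimensional leaves of $\operatorname{Maxspec}\underline Z_{\operatorname{Im}\bc}$. The line used in its construction is fixed pointwise by $\Xi$, and each step is canonical, so the map is $\Xi$-equivariant. Pass to orbits and apply (\ref{parab})(1) and (2).

(3) The map clearly preserves order, and its values are Poisson ideals by \cite[2.4]{BG}. Since $A_{1,\bc}$ is a noetherian Jacobson ring, $I$ contains a power of the intersection of the finitely many primitive ideals $Q\supseteq I$. So the associated variety of $I$ is the union of those of the $Q$. By (2) this is the associated variety of $\mathfrak a=\bigcap_Q\mathfrak p_Q$. Finally, $A_{0,\operatorname{Im}\bc}$ is a finite faithful module over its centre, so its quotient by $\mathfrak aA_{0,\operatorname{Im}\bc}$ has the same support as $Z_{\operatorname{Im}\bc}/\mathfrak a$, and hence the same associated variety.
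\end{proof}

\subsection{}\label{remarks}
\textbf{Remarks. 1.} One cannot replace $\operatorname{Im}\bc$ by $\bc$ in Theorem \ref{sramain}. Take $V=\C^2$, $\Gamma=\{1,s\}$ with $s=-\mathrm{id}$, and $c_s=-1$. Then $A_{1,\bc}$ has the relation $xy-yx=1-s$, and so has a one-dimensional module. But $\operatorname{Maxspec}Z_\bc$ is a smooth quadric, consisting of a single leaf.

\textbf{2.} Theorem \ref{sramain} also has content when $\bc$ is real but irrational. By part (1) we may first move $\bc$ to a very general point of $\langle\bc\rangle$, whose imaginary part is a very general real vector parallel to $\langle\bc\rangle$. The same applies to Theorem \ref{blocks}.

\textbf{3.} The map $Q\mapsto\mathfrak p_Q$ is not in general a bijection: $A_{1,\mathbf0}$ is simple, whatever the leaves of $V/\Gamma$. It would be interesting to describe its image. We have also not shown that $Q\subseteq Q'$ implies $\mathfrak p_Q\subseteq\mathfrak p_{Q'}$, nor that the whole lattice of ideals of $\cH_\lambda$ depends only on $\langle\lambda\rangle$. Theorem \ref{main} gives the latter for the ideals of finite codimension, and we expect both statements to hold.

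\end{document}
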